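# Primitivity of some full free product and full group C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is proved that the full free product of two separable unital C\*-algebras, neither of them $\mathbf C$, is primitive unless both are two-dimensional. Primitivity is also proved for the full C\*-algebras of a large class of groups acting on trees, and for maximal tensor products of all these algebras. In particular $C^*(F_2\times F_2)$ is primitive, which answers a question of Bédos and Omland.

## Introduction.

The full free product $A_1*A_2$ of two unital C\*-algebras is the universal unital C\*-algebra generated by unital copies of them. If the copies are required to commute, one gets the maximal tensor product instead. The guiding examples are full C\*-algebras of discrete groups, for which
$$C^*(G_1)*C^*(G_2)=C^*(G_1*G_2),\qquad C^*(G_1)\otimes_{\max}C^*(G_2)=C^*(G_1\times G_2).$$
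Unlike their reduced counterparts, such algebras have a great many ideals. The natural substitute for simplicity is *primitivity*, the existence of a faithful irreducible representation. For a group, this asks for one irreducible unitary representation that weakly contains all the others.

Yoshizawa [28] and Choi [5] proved that $C^*(F_2)$ is primitive. Murphy [17] added, among other examples, the free product of a nontrivial free group with a nontrivial amenable group, and de la Harpe [12] raised the problem of finding more. Bédos and Omland [2], [3] treated free products of countable amenable groups, and Omland [18] their twisted versions. For algebras, the best result we know is due to Dykema and Torres-Ayala [8]: $A_1*A_2$ is primitive if $A_1$ and $A_2$ are separable and residually finite dimensional and
$$(\dim A_1-1)(\dim A_2-1)\ge2. \tag{1}$$
Torres-Ayala [25] studied amalgamated products of finite dimensional algebras.

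These results leave out general free products, and they do not reach direct products of nonamenable groups. In particular, Bédos and Omland [2] left open whether $C^*(F_2\times F_2)$ is primitive. A minimal tensor product of primitive algebras is primitive, so a positive answer would have followed from Kirchberg's conjecture [15]. That conjecture is false [13].

We show that $C^*(F_2\times F_2)$ is nevertheless primitive, and that (1) suffices for arbitrary separable algebras. The same argument applies to many groups that split as amalgamated products or HNN extensions, including surface groups and right-angled Artin groups with trivial center.

The method comes from Dykema's work on simplicity of reduced free products [7, Lemma 3.1]. There a unitary is split as $v=c_01+c_1y$ with $c_0<1$, and is alternated with high powers of a Haar unitary $u$. In the word $(u^kv)^n$ the part that stays put has size $c_0^n$, however close $c_0$ is to $1$. The high powers make the other parts almost orthogonal to anything given in advance. A full free product has no preferred state and hence no $c_0$, so we introduce one. We tensor a given representation with one in which each edge of a tree contributes a factor $r$ slightly less than $1$. Short words hardly notice this. A long alternating word, however, carries almost all of a vector to a region where the representation can be altered at will. That word can then be made to act like any prescribed unitary.

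The kernel $r^{d(p,q)}$ and its representations go back to Haagerup [11], Pytlik and Szwarc [21] and Valette [26]. Our alteration is a bending deformation in the sense of [14], and the words are of the usual small cancellation kind. The tree actions are those considered by Minasyan and Osin [16]. A parallel problem for permutation representations, high transitivity, is solved in [9].

The results are stated in §1, and §2 collects what we quote. In §3 we construct the long words and the altered representations. In §4 the construction is recast as a property of C\*-algebras and extended to free products. In §5 we show that this property makes maximal tensor products prime. Examples are in §6, and two conjectures in §7.

## §1. Statement of the main results.

A C\*-algebra $A$ is *prime* if $xAy\neq0$ for all nonzero $x,y\in A$. All free products of algebras below are full and unital.

**Theorem 1.** *Let $A_1$ and $A_2$ be unital C\*-algebras of dimension at least two. Then $A_1*A_2$ is prime if and only if they are not both two-dimensional. For separable $A_1$ and $A_2$, this condition is equivalent to primitivity of $A_1*A_2$.*

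Groups act on trees simplicially and without inversions. We call an action *admissible* if

1. there is no proper invariant subtree;
2. there are two hyperbolic elements whose axes have no common end;
3. some segment has finite pointwise stabilizer.

**Theorem 2.** *Let $G$ be a countable group with an admissible action on a tree. Then $C^*(G)$ is primitive if and only if $G$ has no nontrivial finite normal subgroup. In that case the twisted algebra $C^*(G,\omega)$ is primitive for every multiplier $\omega$.*

The positive parts of both theorems are the case $k=1$ of the following.

**Theorem 3.** *Let $k\ge1$ and let*
$$\mathfrak A=\mathfrak A_1\otimes_{\max}\cdots\otimes_{\max}\mathfrak A_k,$$
*where each $\mathfrak A_j$ is of one of these two kinds:*

*(a) a free product $A_1*A_2$ of unital C\*-algebras with $\dim A_1\ge2$ and $\dim A_2\ge3$;*

*(b) an algebra $C^*(G,\omega)$, where $G$ has a faithful admissible action on a tree.*

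*Then $\mathfrak A$ is prime. If $\mathfrak A$ is separable, then it has a faithful irreducible representation whose image contains no nonzero compact operator, and its pure states are weak\* dense in its state space.*

*In particular, $C^*(F_2\times F_2)$ is primitive.*

For groups the construction gives a statement about norms, which is of interest in itself. Write $t$ for the generator of the second factor of $G*\mathbf Z$. For $x\in\mathbf C[G*\mathbf Z]$ and $g\in G$, let $x(g)\in\mathbf C[G]$ be the result of substituting $g$ for $t$.

**Theorem 4.** *Let $G$ have a faithful admissible action on a tree. There is a sequence $(g_i)$ in $G$ such that*
$$\lim_{i\to\infty}\|x(g_i)\|_{C^*(G)}=\|x\|_{C^*(G*\mathbf Z)}\qquad\text{for every }x\in\mathbf C[G*\mathbf Z].$$

The analogous statement for reduced norms was proved in [1] and [19], for large classes of groups, as a route to Robert's selflessness [22]. There the difficulty is the upper bound. For full norms the upper bound is automatic and the lower bound has to be proved.

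## §2. Preliminaries.

We abbreviate "unital completely positive" to "u.c.p." The following facts are standard; see [20, 4.3.6] and [4, 1.4.11 and 3.5.3].

**Proposition 2.1.**

*(i) A primitive C\*-algebra is prime, and a separable prime C\*-algebra is primitive.*

*(ii) If a separable unital C\*-algebra $A\subseteq B(\mathcal H)$ contains no nonzero compact operator, then every state of $A$ is a weak\* limit of vector states.*

*(iii) If $\phi_j:A_j\to M_j$ $(1\le j\le k)$ are u.c.p. maps into mutually commuting von Neumann algebras, then $a_1\otimes\cdots\otimes a_k\mapsto\phi_1(a_1)\cdots\phi_k(a_k)$ extends to a u.c.p. map on the maximal tensor product.*

A *multiplier* on $G$ is a normalized 2-cocycle $\omega:G\times G\to\mathbf T$. An *$\omega$-representation* is a map $\pi$ from $G$ to a unitary group with $\pi(h)\pi(h')=\omega(h,h')\pi(hh')$. The algebra $C^*(G,\omega)$ is generated by the universal one.

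We identify a tree $T$ with its vertex set and write $[p,q]$ for the segment from $p$ to $q$. Its length is $d(p,q)$, also written $|[p,q]|$. Removing an edge leaves two *half-trees*. The *bridge* between two disjoint subtrees is the shortest segment joining them. For the next facts see [6] and [23].

**Proposition 2.2.**

*(i) If an action has a hyperbolic element and no proper invariant subtree, then every edge lies on the axis of a hyperbolic element.*

*(ii) The product of two hyperbolic elements with disjoint axes is hyperbolic, and its axis contains the bridge between them.*

*(iii) The action of $G_1*_HG_2$ on its Bass–Serre tree satisfies conditions 1 and 2 of §1 if $[G_1:H]\ge2$ and $[G_2:H]\ge3$. So does that of an HNN extension in which both associated subgroups are proper.*

Let $G$ act on $T$ and fix $0<r<1$. There is a Hilbert space $\mathcal K$, densely spanned by unit vectors $\xi_p$ $(p\in T)$, with
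$$\langle\xi_p,\xi_q\rangle=r^{d(p,q)}.$$
For instance, choose a root $o$ and take
$$\xi_p=r^{d(o,p)}\delta_o+\sqrt{1-r^2}\sum_{z\in[o,p],\,z\neq o}r^{d(z,p)}\delta_z\in\ell^2(T).$$
The formula $\sigma(h)\xi_p=\xi_{hp}$ defines a unitary representation of $G$ on $\mathcal K$. For $p\ne q$ define $\eta(p,q)$ by
$$\xi_q=c_0\,\xi_p+c_1\,\eta(p,q),\qquad c_0=r^{d(p,q)},\quad c_1=\sqrt{1-c_0^2}. \tag{2}$$
This takes the place of the splitting $v=c_01+c_1y$ in [7].

**Lemma 2.3.**

*(i) $\eta(p,q)$ is a unit vector, and $\|\xi_q-\eta(p,q)\|\le\sqrt2\,r^{d(p,q)}$.*

*(ii) $\eta(p,q)\perp\xi_z$ whenever $p\in[z,q]$.*

*(iii) Fix $z\in T$. As $(p,q)$ runs over the edges directed away from $z$, the vectors $\eta(p,q)$ form an orthonormal basis of $\mathcal K\ominus\mathbf C\xi_z$.*

*Proof.* If $p\in[z,q]$ then $\langle\xi_q,\xi_z\rangle=c_0\langle\xi_p,\xi_z\rangle$, which gives (ii). Taking $z=p$ shows that (2) is an orthogonal decomposition. So $\eta(p,q)$ is a unit vector and $\|\xi_q-\eta(p,q)\|^2=2-2c_1\le2c_0^2$.

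For (iii), let $(p,q)$ and $(p',q')$ be distinct such edges with $d(z,q')\le d(z,q)$. By (ii), $\eta(p,q)$ is orthogonal to $\xi_z$, $\xi_{p'}$ and $\xi_{q'}$. Finally, (2) and induction on $d(z,q)$ put every $\xi_q$ in the span of $\xi_z$ and these vectors. ∎

## §3. Long words that can do anything.

Throughout this section $G$ has a faithful admissible action on $T$.

**Definition 3.1.** A segment $\gamma$ of length $n$ is *rigid* if, for every $h\in G\setminus\{1\}$, the intersection $\gamma\cap h\gamma$ is empty or has length less than $n/3$.

**Lemma 3.2.** *There is a vertex $o$ for which there are arbitrarily long rigid segments of the form $[o,go]$, $g\in G$.*

*Proof.* **Step 1.** *Every half-tree $Y$ contains an axis, and contains a translate of any given finite set.*

By Proposition 2.2(i), some hyperbolic $h$ translates towards $Y$ along an axis through the edge bounding $Y$. For each vertex $z$ we have $h^mz\in Y$ for all large $m$. One of the two axes in condition 2 does not have the repelling end of $h$ as an end. Its projection to the axis of $h$ is therefore bounded in the repelling direction, so $h^m$ moves it into $Y$ for large $m$.

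**Step 2.** *Some segment has trivial pointwise stabilizer.*

Among segments of positive length, choose $I=[p,q]$ whose pointwise stabilizer $F$ is finite and of least order. Let $Y$ be the half-tree containing $q$ that is bounded by the last edge of $I$. For $z\in Y$ the segment $[p,z]$ contains $I$, so its stabilizer is $F$ by minimality. Thus $F$ fixes $Y$ pointwise.

Given any vertex $z$, choose $h$ with $h(I\cup\{z\})\subseteq Y$. Then $h^{-1}Fh$ fixes $I$, so it equals $F$, and it also fixes $z$. As the action is faithful, $F=\{1\}$.

**Step 3.** *Choice of two elements $a$ and $b$.*

The half-trees at the two ends of $I$ contain axes, and the bridge between these contains $I$. By Proposition 2.2(ii), $I$ lies on the axis $\Lambda$ of a hyperbolic element $a$. Let $\ell$ be its translation length and put $D=|I|+2\ell$. A subsegment of $\Lambda$ of length $|I|+\ell$ contains some $a^jI$, so it has trivial pointwise stabilizer. It follows that
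$$h\Lambda\ne\Lambda\quad\Longrightarrow\quad h\Lambda\cap\Lambda\text{ contains no segment of length }D. \tag{3}$$
Indeed, on such a segment $a$ and one of $ha^{\pm1}h^{-1}$ would translate in the same direction. They would agree on a subsegment of length $D-\ell$, hence be equal, and this gives $h\Lambda=\Lambda$.

Since $T\neq\Lambda$, some half-tree is disjoint from $\Lambda$. Let $b$ be a hyperbolic element with axis in that half-tree. The lines $\Lambda$ and $b\Lambda$ project to two different vertices of the axis of $b$, so they are disjoint. Write the bridge between them as $[o',bo]$ with $o,o'\in\Lambda$, and let $\beta\ge1$ be its length.

**Step 4.** *The words.*

For large $N$ put $h_0=1$, $h_j=h_{j-1}a^{N+j}b$, and
$$g=h_{10}=a^{N+1}b\,a^{N+2}b\cdots a^{N+10}b .$$
For $1\le j\le10$ let
$$\Lambda_j=h_{j-1}\Lambda,\qquad P_j=h_{j-1}[o,a^{N+j}o'],\qquad B_j=h_{j-1}a^{N+j}[o',bo].$$
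Then $P_j\subseteq\Lambda_j$, and $B_j$ is the bridge from $\Lambda_j$ to $h_j\Lambda$. Hence the path $P_1B_1\cdots P_{10}B_{10}$ does not backtrack. It is the segment $\gamma=[o,go]$, and $\gamma\cap\Lambda_j=P_j$.

Let $n=|\gamma|$. For large $N$ we have $|P_j|=(N+j)\ell+\text{const}$. So we may assume that the numbers $|P_j|$ are distinct, that they exceed $2D+\beta$, and that
$$n\ge9\max_j\,(|P_j|+\beta). \tag{4}$$
By (3), a translate of $\Lambda$ other than $\Lambda_1,\dots,\Lambda_{10}$ contains no $P_j$ and meets $\gamma$ in length at most $2D+\beta$.

Suppose that $\gamma\cap h\gamma$ has length at least $n/3$. By (4) it contains two consecutive pieces $P_j$, $P_{j+1}$, together with the edges of $\gamma$ adjacent to them. Let $i\in\{j,j+1\}$. The two edges adjacent to $P_i$ are not on $\Lambda_i$, so $h\gamma\cap\Lambda_i=P_i$. Therefore
$$\gamma\cap h^{-1}\Lambda_i=h^{-1}P_i .$$
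This segment is longer than $2D+\beta$, so it is one of $P_1,\dots,P_{10}$. Comparing lengths gives $h^{-1}P_i=P_i$.

Thus $h$ preserves both $P_j$ and $P_{j+1}$. It then fixes the ends of the bridge $B_j$ between them, and so fixes $P_j$ pointwise. Since $|P_j|\ge D$, we get $h=1$. Hence $\gamma$ is rigid. ∎

Now let $M\subseteq B(\mathcal H)$ be a von Neumann algebra, let $\pi$ be an $\omega$-representation of $G$ in $M$, and let $w\in M$ be a unitary. Put $\tilde\pi=\pi\otimes\sigma$. This is an $\omega$-representation in $M\bar\otimes B(\mathcal K)$.

**Proposition 3.3.** *Let $\gamma=[o,go]$ be rigid of length $n\ge12$, and put $K=\lfloor n/6\rfloor-1$. There are unitaries $C(p,q)\in M\bar\otimes B(\mathcal K)$, for $p,q\in T$, with the following properties.*

*(i) $C(p,q)C(q,z)=C(p,z)$ and $\tilde\pi(h)C(p,q)\tilde\pi(h)^*=C(hp,hq)$.*

*(ii) If $d(p,q)\le n/3$, then $C(p,q)$ is the identity on $\mathcal H\otimes\xi_q$.*

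*(iii) The formula $\rho(h)=C(o,ho)\tilde\pi(h)$ defines an $\omega$-representation of $G$, and*
$$\|\rho(g)(\psi\otimes\xi_o)-w\psi\otimes\xi_o\|\le3r^K\|\psi\|\qquad(\psi\in\mathcal H).$$

*Proof.* Write $x_-=o$ and $x_+=go$. Let $m_-$ be the vertex of $\gamma$ at distance $\lfloor n/2\rfloor$ from $x_-$, let $m_+$ be the next vertex, and let $e$ be the edge joining them. Let $y_\pm\in\gamma$ be at distance $K$ from $x_\pm$. Then $y_\pm\in[m_\pm,x_\pm]$ and
$$d(m_\pm,y_\pm)\ge n/2-1-K\ge n/3 .$$
Put $\eta_\pm=\eta(y_\pm,x_\pm)$. For either sign $s$, any $h\in G$ and any $z\in T$, we have
$$\big|[hm_s,z]\cap[hm_s,hx_s]\big|\le n/3\quad\Longrightarrow\quad\sigma(h)\eta_s\perp\xi_z. \tag{5}$$
Indeed, the hypothesis gives $hy_s\in[z,hx_s]$, and Lemma 2.3(ii) applies.

Taking $h=1$, $s=+$ and $z\in\{x_-,y_-\}$ in (5) shows that $\eta_+\perp\eta_-$. Next suppose that $h\neq1$ and that the edge $he$ lies on $\gamma$. For $z\in\gamma$, the intersection in (5) is contained in $\gamma\cap h\gamma$, so (5) applies by rigidity. As $\eta_\pm$ are linear combinations of such $\xi_z$, we obtain
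$$\sigma(h)\eta_s\perp\eta_{s'}\qquad\text{for all signs }s,s',\text{ if }h\ne1\text{ and }he\subseteq\gamma. \tag{6}$$

Let $H$ be the stabilizer of $e$. By what we have just shown, the vectors $\sigma(h)\eta_\pm$ $(h\in H)$ are orthonormal. Let $Q$ be the projection onto their closed span. Let $E_h$ be the rank one partial isometry taking $\sigma(h)\eta_+$ to $\sigma(h)\eta_-$. Put $W=w\pi(g)^*$ and
$$V=1\otimes(1-Q)+\sum_{h\in H}\Big(\pi(h)W\pi(h)^*\otimes E_h+\pi(h)W^*\pi(h)^*\otimes E_h^*\Big).$$
The summands live on mutually orthogonal subspaces, so the sum converges strongly. Thus $V$ is a self-adjoint unitary in $M\bar\otimes B(\mathcal K)$, and
$$V(\psi\otimes\eta_+)=W\psi\otimes\eta_-. \tag{7}$$
Conjugation by an element of $\tilde\pi(H)$ permutes the summands, so $V$ commutes with $\tilde\pi(H)$.

We may therefore define, for each unoriented edge $f$ of $T$,
$$V(f)=\begin{cases}\tilde\pi(h)V\tilde\pi(h)^*&\text{if }f=he,\\ 1&\text{if }f\notin Ge.\end{cases}$$
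Note that $V(f)$ is the identity on $\mathcal H\otimes\xi$ whenever $\xi$ is orthogonal to $\sigma(h)\eta_\pm$ for all $h$ with $he=f$. If $f_1,\dots,f_l$ are the edges of $[p,q]$, in order from $p$ to $q$, set
$$C(p,q)=V(f_1)\cdots V(f_l).$$

Since $V(f)^2=1$ and $\tilde\pi(h)V(f)\tilde\pi(h)^*=V(hf)$, we have (i).

Suppose $d(p,q)\le n/3$ and $he$ lies on $[p,q]$. Then $d(hm_\pm,q)\le n/3$, so $\sigma(h)\eta_\pm\perp\xi_q$ by (5). Hence every factor of $C(p,q)$ is the identity on $\mathcal H\otimes\xi_q$, proving (ii).

By (i),
$$\rho(h)\rho(h')=C(o,ho)\,C(ho,hh'o)\,\tilde\pi(h)\tilde\pi(h')=\omega(h,h')\rho(hh').$$
By (6), for each edge $f\ne e$ of $\gamma$ the operator $V(f)$ is the identity on $\mathcal H\otimes\eta_+$ and on $\mathcal H\otimes\eta_-$. Together with (7), this gives
$$C(o,go)\big(\pi(g)\psi\otimes\eta_+\big)=w\psi\otimes\eta_- .$$
On the other hand, $\rho(g)(\psi\otimes\xi_o)=C(o,go)(\pi(g)\psi\otimes\xi_{x_+})$. By Lemma 2.3(i), $\|\xi_{x_\pm}-\eta_\pm\|\le\sqrt2\,r^K$. Since $x_-=o$ and $2\sqrt2<3$, we obtain (iii). ∎

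Using Lemma 3.2, fix rigid segments $[o,g_io]$ of lengths $n_i\to\infty$, and put
$$r_i=1-n_i^{-1/2}.$$
Then $r_i\to1$, while $r_i^{\lfloor n_i/6\rfloor-1}\to0$. These choices do not depend on $\pi$ or $w$. Let $\rho_i$ be the representation given by Proposition 3.3 for $g_i$ and $r_i$, and let $J_i$ be the isometry $\psi\mapsto\psi\otimes\xi_o$.

**Corollary 3.4.** *For every $h\in G$ we have $\|\rho_i(h)J_i-J_i\pi(h)\|\to0$. Moreover, $\|\rho_i(g_i)J_i-J_iw\|\to0$.*

*Proof.* Once $d(o,ho)\le n_i/3$, Proposition 3.3(ii) gives $\rho_i(h)J_i\psi=\pi(h)\psi\otimes\xi_{ho}$, and
$$\|\xi_{ho}-\xi_o\|^2=2-2r_i^{d(o,ho)}\to0 .$$
The second assertion is Proposition 3.3(iii). ∎

*Proof of Theorem 4.* Substituting $g_i$ for $t$ is a group homomorphism $G*\mathbf Z\to G$, so $\|x(g_i)\|\le\|x\|$. Represent $C^*(G*\mathbf Z)$ faithfully on $\mathcal H$. Take $M=B(\mathcal H)$, let $\pi$ be the restriction to $G$, and let $w=t$. The asymptotic intertwining relations of Corollary 3.4 pass to inverses, products and linear combinations. Hence $\|\rho_i(x(g_i))J_i-J_ix\|\to0$, and so $\liminf_i\|x(g_i)\|\ge\|x\|$. ∎

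## §4. Full free products.

**Definition 4.1.** A unital C\*-algebra $A$ is *pliable* if the following holds for every von Neumann algebra $M$, every unital \*-homomorphism $\pi:A\to M$ and every unitary $w\in M$. There is a net of u.c.p. maps $\phi_\lambda:A\to M$ and contractions $c_\lambda\in A$ such that, in the weak operator topology,
$$\phi_\lambda(a)\to\pi(a)\quad(a\in A),\qquad\phi_\lambda(c_\lambda)\to w .$$

It matters that $\phi_\lambda$ takes its values in $M$, since this is what will let us treat commuting algebras one at a time.

**Proposition 4.2.** *If $G$ has a faithful admissible action on a tree, then $C^*(G,\omega)$ is pliable.*

*Proof.* Extend $\rho_i$ to $C^*(G,\omega)$ and put $\phi_i=J_i^*\rho_i(\cdot)J_i$. Since $\rho_i$ takes values in $M\bar\otimes B(\mathcal K)$, the map $\phi_i$ takes values in $M$. Let $c_i$ be the canonical unitary of $g_i$ and apply Corollary 3.4. ∎

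**Proposition 4.3.** *Let $A_1$ and $A_2$ be unital C\*-algebras with $\dim A_1\ge2$ and $\dim A_2\ge3$. Then $A=A_1*A_2$ is pliable.*

*Proof.* We find a free product of finite groups in the biduals, alter its representation as in §3, and extend the result to $A$.

A von Neumann algebra without three nonzero orthogonal projections is $\mathbf C$, $\mathbf C^2$ or $M_2(\mathbf C)$. So there are unital subalgebras $B_j\subseteq A_j^{**}$ with $B_1\cong\mathbf C^2$, and with $B_2\cong\mathbf C^3$ or $B_2\cong M_2(\mathbf C)$. Each is a twisted group algebra $B_j=C^*(G_j,\omega_j)$. Here $G_1=\mathbf Z/2$, and $G_2$ is $\mathbf Z/3$ or, using the Pauli matrices, $(\mathbf Z/2)^2$. Write $u_h\in B_j$ $(h\in G_j)$ for the canonical unitaries.

The group $G=G_1*G_2$ acts on its Bass–Serre tree with trivial edge stabilizers. By Proposition 2.2(iii) this action is faithful and admissible. Let $o_j$ be the vertex with stabilizer $G_j$.

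Let $M\subseteq B(\mathcal H)$, $\pi$ and $w$ be given. The restriction of $\pi$ to $A_j$ extends to a normal \*-homomorphism $\pi_j:A_j^{**}\to M$. Multiplying the unitaries $\pi_j(u_h)$ along reduced words defines an $\omega$-representation $\pi_0$ of $G$ in $M$, for a multiplier $\omega$ that extends $\omega_1$ and $\omega_2$.

Apply Proposition 3.3 to $\pi_0$ and $w$, with $g=g_i$ and $r=r_i$, taking $i$ so large that $d(o,o_j)\le n_i/3$ for $j=1,2$. Put $C_j=C(o,o_j)$. By parts (i) and (ii) of that proposition, $C_j$ is the identity on $\mathcal H\otimes\xi_{o_j}$, and
$$\rho_i(h)=C_j\,\tilde\pi_0(h)\,C_j^*\qquad(h\in G_j). \tag{8}$$

We now extend $\tilde\pi_0|_{G_j}$ to $A_j^{**}$. The group $G_j$ fixes $\xi_{o_j}$, and it freely permutes the basis of $\mathcal K\ominus\mathbf C\xi_{o_j}$ given by Lemma 2.3(iii). So we may identify this complement with $\ell^2(G_j)\otimes\ell^2(\mathbf N)$, with $G_j$ acting by left translation on the first factor. On its tensor product with $\mathcal H$, define a unitary $U_j\in M\bar\otimes B(\ell^2(G_j)\otimes\ell^2(\mathbf N))$ by
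$$U_j(\psi\otimes\delta_h\otimes\delta_m)=\pi_0(h)\psi\otimes\delta_h\otimes\delta_m .$$
On this space
$$U_j^*\,\tilde\pi_0(h)\,U_j=1\otimes\lambda_j(u_h)\otimes1\qquad(h\in G_j),$$
where $\lambda_j$ is the twisted regular representation of $B_j$. Note that $\lambda_j$ contains every irreducible representation of $B_j$.

Choose an infinite cardinal $\kappa$ so large that each $A_j^{**}$ has a faithful normal unital representation $\theta_j$ in which every irreducible representation of $B_j$ has multiplicity $\kappa$. Replace $\mathcal K$ by $\mathcal K\otimes\ell^2(\kappa)$, all operators by their amplifications, and each $\xi_p$ by $\xi_p\otimes\delta_0$. We can then realize $\theta_j$ on $\ell^2(G_j)\otimes\ell^2(\mathbf N)\otimes\ell^2(\kappa)$ in such a way that it extends $\lambda_j\otimes1\otimes1$.

Let $\Theta_j$ be the direct sum of $\pi_j\otimes1$, acting on $\mathcal H\otimes\xi_{o_j}\otimes\ell^2(\kappa)$, and $U_j(1\otimes\theta_j(\cdot))U_j^*$, acting on the complement. This is a normal unital \*-homomorphism $A_j^{**}\to M\bar\otimes B(\mathcal K)$, and $\Theta_j(u_h)=\tilde\pi_0(h)$ for $h\in G_j$. By the universal property of $A$, there is a unital \*-homomorphism
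$$R_i:A\to M\bar\otimes B(\mathcal K),\qquad R_i(a)=C_j\Theta_j(a)C_j^*\quad(a\in A_j).$$
Put $\phi_i=J_i^*R_i(\cdot)J_i$. This is a u.c.p. map from $A$ to $M$.

For $a\in A_j$ we have $R_i(a)(\psi\otimes\xi_{o_j})=\pi(a)\psi\otimes\xi_{o_j}$. Hence
$$\|R_i(a)J_i-J_i\pi(a)\|\le2\|a\|\,\|\xi_o-\xi_{o_j}\|\to0\qquad(i\to\infty).$$
The elements $a\in A$ for which the left side tends to zero form a closed subalgebra, which is therefore all of $A$. Thus $\phi_i(a)\to\pi(a)$ in norm for every $a\in A$.

By (8) and normality of $\Theta_j$, the von Neumann algebra $R_i(A)''$ contains $\rho_i(G_1)$ and $\rho_i(G_2)$. So it contains $\rho_i(g_i)$. By the Kaplansky density theorem, $J_i^*\rho_i(g_i)J_i$ is in the weak closure of $\{\phi_i(c):c\in A,\ \|c\|\le1\}$. Finally, $J_i^*\rho_i(g_i)J_i\to w$ in norm by Corollary 3.4. This provides the required net. ∎

## §5. Maximal tensor products.

In this section $\mathfrak A=\mathfrak A_1\otimes_{\max}\cdots\otimes_{\max}\mathfrak A_k$, where every $\mathfrak A_j$ is pliable.

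**Lemma 5.1.** *Let $M_1,\dots,M_k\subseteq B(\mathcal H)$ be mutually commuting von Neumann algebras. Let $\pi_j:\mathfrak A_j\to M_j$ be unital \*-homomorphisms and let $w_j\in M_j$ be unitaries. Write $\pi$ for the resulting representation of $\mathfrak A$, and put $w=w_1\cdots w_k$. Then there is a net of u.c.p. maps $\Phi_\lambda:\mathfrak A\to B(\mathcal H)$ and contractions $c_\lambda\in\mathfrak A$ such that, strongly,*
$$\Phi_\lambda(x)\to\pi(x),\qquad\Phi_\lambda(xc_\lambda y)\to\pi(x)\,w\,\pi(y)\qquad(x,y\in\mathfrak A).$$

*Proof.* First let $k=1$. Take $\phi_\lambda$ and $c_\lambda$ from Definition 4.1, and take Stinespring dilations $\phi_\lambda=J_\lambda^*\rho_\lambda(\cdot)J_\lambda$. For $\psi\in\mathcal H$,
$$\|\rho_\lambda(y)J_\lambda\psi-J_\lambda\pi(y)\psi\|^2=\langle\phi_\lambda(y^*y)\psi,\psi\rangle-2\operatorname{Re}\langle\phi_\lambda(y)\psi,\pi(y)\psi\rangle+\|\pi(y)\psi\|^2\to0$$
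and
$$\|\rho_\lambda(c_\lambda)J_\lambda\psi-J_\lambda w\psi\|^2\le2\|\psi\|^2-2\operatorname{Re}\langle\phi_\lambda(c_\lambda)\psi,w\psi\rangle\to0 .$$
The first estimate gives the first limit. For the second limit, apply the estimates in turn to $y$ and $\psi$, to $c_\lambda$ and $\pi(y)\psi$, and to $x$ and $w\pi(y)\psi$.

For general $k$, choose such a net for each $j$, with maps into $M_j$, and index by the product of the directed sets. Let $\Phi_\lambda$ be the product of the $k$ maps, given by Proposition 2.1(iii), and let $c_\lambda$ be the tensor product of the $k$ contractions. Multiplication is jointly strongly continuous on bounded sets, so both limits hold when $x$ and $y$ are elementary tensors. They extend to all $x$ and $y$ by linearity and density. ∎

**Proposition 5.2.** *The algebra $\mathfrak A$ is prime, and it contains no nonzero projection $p$ with $p\mathfrak Ap=\mathbf Cp$.*

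*Proof.* Let $\pi$ be a faithful unital representation of $\mathfrak A$ on $\mathcal H$, with restrictions $\pi_j$ to $\mathfrak A_j$. The von Neumann algebras $N_j=\pi_j(\mathfrak A_j)''$ commute with each other.

Consider the space $\mathcal H\otimes\mathcal H\otimes(\mathbf C^2)^{\otimes k}$, and write $e^{(j)}_{ab}$ for the matrix units acting on the $j$th copy of $\mathbf C^2$. Let $M_j$ be generated by $N_j\bar\otimes N_j$ and these four matrix units. The algebras $M_j$ commute with each other. Define $\pi_j':\mathfrak A_j\to M_j$ and $w_j\in M_j$ by
$$\pi_j'(a)=\pi_j(a)\otimes1\otimes e_{11}^{(j)}+1\otimes\pi_j(a)\otimes e_{22}^{(j)},\qquad w_j=1\otimes1\otimes\big(e_{12}^{(j)}+e_{21}^{(j)}\big).$$
The resulting representation $\pi'$ of $\mathfrak A$ acts as $\pi\otimes1$ on $\mathcal H\otimes\mathcal H\otimes\delta_1^{\otimes k}$, and as $1\otimes\pi$ on $\mathcal H\otimes\mathcal H\otimes\delta_2^{\otimes k}$. The unitary $w=w_1\cdots w_k$ exchanges these two subspaces. Therefore
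$$\pi'(x)\,w\,\pi'(y)\big(\psi\otimes\psi'\otimes\delta_2^{\otimes k}\big)=\pi(x)\psi\otimes\pi(y)\psi'\otimes\delta_1^{\otimes k}.$$
If $x$ and $y$ are nonzero, this shows that $\pi'(x)w\pi'(y)\ne0$. By Lemma 5.1, $xc_\lambda y\ne0$ for some $\lambda$. Hence $\mathfrak A$ is prime.

Now suppose that $p$ is a projection with $p\mathfrak Ap=\mathbf Cp$. Apply Lemma 5.1 to $\pi\otimes1$ on $\mathcal H\otimes\mathbf C^2$. Take $M_1=N_1\otimes M_2(\mathbf C)$ and $w_1=1\otimes\operatorname{diag}(1,-1)$, and for $j>1$ take $M_j=N_j\otimes1$ and $w_j=1$. We have $pc_\lambda p=\alpha_\lambda p$ with $|\alpha_\lambda|\le1$. Along a subnet $\alpha_\lambda$ converges to some $\alpha$, and then
$$\pi(p)\otimes\operatorname{diag}(1,-1)=\alpha\,\pi(p)\otimes1 .$$
This forces $p=0$. ∎

*Proof of Theorem 3.* By Propositions 4.2, 4.3 and 5.2, $\mathfrak A$ is prime. If it is separable, Proposition 2.1(i) gives a faithful irreducible representation. If its image contained a nonzero compact operator, it would contain all compact operators. A rank one projection would then contradict Proposition 5.2. The vector states of this representation are pure, and they are dense by Proposition 2.1(ii).

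Finally, $C^*(F_2\times F_2)=C^*(F_2)\otimes_{\max}C^*(F_2)$, and $C^*(F_2)=C(\mathbf T)*C(\mathbf T)$ is of kind (a). ∎

*Proof of Theorems 1 and 2.* A unital C\*-algebra with nontrivial center is not prime. If $p$ and $q$ are the generating projections of $\mathbf C^2*\mathbf C^2$, then $(p-q)^2$ is central and is not a scalar. In all other cases of Theorem 1, Theorem 3 applies with $k=1$.

In Theorem 2, the average of a nontrivial finite normal subgroup is a nontrivial central projection of $C^*(G)$. If $G$ has no such subgroup, then the action is faithful, because its kernel is finite by condition 3. So Theorem 3 applies again. ∎

## §6. Examples.

**Proposition 6.1.** *Let $G=G_1*_HG_2$ with $[G_1:H]\ge2$ and $[G_2:H]\ge3$, or let $G$ be an HNN extension over $H$ in which both associated subgroups are proper. If $H\cap gHg^{-1}$ is finite for some $g\in G$, then the action of $G$ on its Bass–Serre tree is admissible.*

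*Proof.* Conditions 1 and 2 are Proposition 2.2(iii). If $e$ is an edge with stabilizer $H$, then a segment containing $e$ and $ge$ has finite pointwise stabilizer. ∎

**Corollary 6.2.** *The algebra $C^*(G)$ is primitive whenever $G$ is a direct product of finitely many countable groups, each of which is one of the following:*

*(a) a free product of two nontrivial groups, not both of order two;*

*(b) the fundamental group of a closed orientable surface of genus at least two;*

*(c) a finitely generated group with infinitely many ends and no nontrivial finite normal subgroup;*

*(d) a finitely generated right-angled Artin group with trivial center.*

*Proof.* By Theorem 3 it suffices to write each of these as a finite direct product of groups that satisfy Proposition 6.1 and have no nontrivial finite normal subgroup.

In (a), $H$ is trivial and the action is faithful. The groups in (b) are torsion free, and are amalgams of nonabelian free groups over a cyclic subgroup that is malnormal in each factor. In (c), Stallings' theorem [24] gives a splitting as in Proposition 6.1 with $H$ finite.

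The groups in (d) are torsion free. They are direct products of right-angled Artin groups whose graphs have at least two vertices and connected complement. Consider one such factor. Fix a vertex $v$, and let $H$ be generated by the neighbors of $v$. The group is the amalgam over $H$ of $H\times\langle v\rangle$ and the subgroup generated by all vertices other than $v$. The subgroup $H$ has infinite index in both.

Choose a walk $v=v_0,v_1,\dots,v_m=v$ in the complement graph that visits every vertex, and put $g=v_0v_1\cdots v_m$. Suppose $xg=gy$, where $x,y\in H$ are written as reduced words. Then $xg$ and $gy$ are reduced words. By the normal form theorem [10], they differ by interchanges of adjacent commuting letters.

Since $x$ does not involve $v_0$ and $gy$ begins with $v_0$, every letter of $x$ is a neighbor of $v_0$. Hence $x$ does not involve $v_1$, and we may cancel $v_0$ and repeat. In the end every letter of $x$ is a neighbor of every vertex, itself included, so $x=1$. Thus $H\cap gHg^{-1}=\{1\}$. ∎

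A group with nontrivial center cannot have a primitive C\*-algebra. So (d) determines exactly which finitely generated right-angled Artin groups have one.

## §7. Conjectures.

We end with two statements that we have not proved.

An infinite group with property (T) has a nontrivial central projection in its full C\*-algebra. Hence the action on a tree in Theorem 2 cannot be replaced by hyperbolicity alone. We expect that for hyperbolic groups this is the only further obstruction.

**Conjecture 7.1.** *Let $G$ be a nonelementary hyperbolic group with no nontrivial finite normal subgroup. Then $C^*(G)$ is primitive if and only if $G$ does not have property (T).*

Theorem 2 confirms this for the groups that have an admissible action.

Separability entered our proof of primitivity only through Proposition 2.1(i). That step can fail for nonseparable algebras, by an example of Weaver [27].

**Conjecture 7.2.** *The free product $A_1*A_2$ of any two unital C\*-algebras with $\dim A_1\ge2$ and $\dim A_2\ge3$ is primitive.*
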